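\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
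\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{A uniform entropy bound and convergence rates\\ for the mean-field limit of planar Coulomb particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duerinckx and Jabin~\cite{DJ} recently derived the two-dimensional Vlasov--Poisson equation from Newton's equations for point particles, with neither cutoff nor noise. Convergence rates for the marginals, and moment bounds and tightness for the fluctuations, were left open. We settle these questions for smooth positive solutions and both signs of the interaction. The relative entropy of the whole $N$-particle system is bounded uniformly in $N$, the fluctuation process satisfies a functional central limit theorem, and the marginals converge weakly at rate $1/N$. We also identify the coefficient of $1/N$ in the first marginal.
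\end{abstract}

\tableofcontents

\section{Introduction}
Let $K(x)=\kappa x/|x|^2$ be the Coulomb force on $\R^2$, which is repulsive for $\kappa>0$ and attractive for $\kappa<0$. Let $z_i=(x_i,v_i)$, $1\le i\le N$, solve
\begin{equation}\label{eq:newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j),
\end{equation}
with independent initial values of density $f_0$. Denote by $F_N(t)$ the joint density of the particles and by $F_{N,k}(t)$ its $k$th marginal. Duerinckx and Jabin~\cite{DJ} proved that
\begin{equation}\label{eq:chaos}
F_{N,k}(t)\to f_t^{\otimes k}\quad\text{weakly as }N\to\infty,
\end{equation}
where $f$ is a sufficiently regular solution of the Vlasov--Poisson equation
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\quad \rho=\int f\,dv.
\end{equation}
They also identified the finite-dimensional distributions of the limiting fluctuations. Earlier derivations of Vlasov equations concern Lipschitz forces~\cite{BH,Do}, bounded forces~\cite{JW}, singularities milder than $|x|^{-1}$~\cite{HJ}, locally square integrable forces~\cite{BDJ}, or Coulomb forces with an $N$-dependent cutoff~\cite{LP,FP}. The planar Coulomb force with Brownian noise was treated in \cite{BJS} and, for noise vanishing at a controlled rate, in \cite{NN}.

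The arguments of \cite{DJ,NN} proceed by weak compactness. Nam and Nguyen~\cite[Section~1.2]{NN} pose the problem of finding quantitative estimates. In \cite[Section~1.3]{DJ}, tightness of the fluctuations in path space is stated as an open problem. It is also explained there that the results give no moment bounds, and that a quantitative version of the method would give at best a small negative power of $N$ in \eqref{eq:chaos}. For smooth forces the rate is $1/N$, and the next term in the expansion is known~\cite{Du}.

Our aim is to obtain such results for the singular system \eqref{eq:newton}. The central estimate is
\begin{equation}\label{eq:entropy}
\sup_{N\ge2}\,\sup_{t\le T}\Ent\bigl(F_N(t)\mid f_t^{\otimes N}\bigr)<\infty,
\end{equation}
where $\Ent(F\mid G)=\int F\log(F/G)$ is not divided by $N$ (Theorem~\ref{th:entropy}). It implies \eqref{eq:chaos} in total variation for every $k=o(N)$. We then show that the fluctuation field follows the linearized Vlasov equation up to an error of order $N^{-1/2}$ in every $L^p$, and that it converges in path space (Theorem~\ref{th:fluct}). Finally, we obtain the rate $1/N$ and the first correction to \eqref{eq:VP} (Theorem~\ref{th:marg}).

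We describe the main points of the proof. Let $\ell_t$ be the value of $\log(F_N(t)/f_t^{\otimes N})$ along the motion. Then
\[
\frac{d\ell_t}{dt}=-\frac1{N-1}\sum_{i\ne j}\bigl(K(x_i-x_j)-E(x_i)\bigr)\cdot\nabla_v\log f(z_i).
\]
Jabin and Wang~\cite{JW} observed that the summand is centered in each variable. For bounded $K$, the right-hand side therefore has exponential moments under $f_t^{\otimes N}$, uniformly in $N$. For the Coulomb force, its variance is already infinite. We separate the interactions at distance less than $N^{-6/5}$ from the others. The others are written as a time derivative plus a better behaved sum, by means of the resolvent of free transport. This is a form of velocity averaging~\cite{GLPS}, whose relevance to the problem was shown in \cite{DJ}. The close encounters are examined on short time intervals and sorted by relative velocity, as in \cite{HJ}. We control them by an energy estimate that allows for tightly bound clusters.

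These reductions are justified only as long as $\ell_t\le M\log N$, where $M$ is an arbitrary constant. A Gronwall inequality for the entropy would bound the probability of crossing this level by $C/\log N$, which is far too weak for \eqref{eq:entropy}. Here we use the idea of Hino and Matsuura~\cite{HM}. In their work on Varadhan's asymptotics, they differentiate an $L^{p(t)}$ norm with a \emph{decreasing} exponent, and the resulting logarithmic term absorbs a perturbation that is only exponentially integrable. We apply this to a stopped version of
\[
\E\bigl[e^{q(t)\ell_t}\bigr]=\int\Bigl(\frac{F_N(t)}{f_t^{\otimes N}}\Bigr)^{1+q(t)}f_t^{\otimes N},\qquad q(t)=e^{-\Lambda t}.
\]
The constant $\Lambda$ does not depend on $M$, so the probability of crossing can be made smaller than any given power of $N$. Time-dependent exponents go back to Gross~\cite{Gr}, and $L^p$ bounds for flows with exponentially integrable divergence to Cruzeiro~\cite{Cr}.

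Section~2 fixes the setting and states the results. Theorem~\ref{th:entropy} is proved in Section~3, and Theorems~\ref{th:fluct} and \ref{th:marg} in Section~4. Section~5 contains the proofs of two auxiliary propositions and a class of examples.

\section{Framework}
Fix $\kappa\ne0$ and $T>0$. We write $z=(x,v)\in\R^4$, $Z=(X,V)=(z_1,\dots,z_N)$, and $\la z\ra=(1+|z|^2)^{1/2}$. The Schwartz space on $\R^4$ is denoted by $\cS$.

\begin{defn}
A smooth function on $[0,T]\times\R^4$ is \emph{admissible} if it and each of its derivatives are bounded by a polynomial in $|z|$.
\end{defn}

The following hypothesis is in force throughout. It holds for every $T$ for a class of initial data that includes all Gaussian densities (Example~\ref{ex}).

\begin{assumption}\label{as}
The function $f$ is a positive solution of \eqref{eq:VP} on $[0,T]\times\R^4$ with total mass one, $\log f$ is admissible, and $f\le Ce^{-c|z|}$ for some $C,c>0$.
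\end{assumption}

In particular, all derivatives of $f$ decay exponentially, and $E$ is bounded together with all its derivatives. Let $\bP_t$ be the measure with density $f_t^{\otimes N}$ and $\bE_t$ its expectation. Let $Z_t$ be the solution of \eqref{eq:newton} with initial law $\bP_0$. The symbols $\PP$, $\E$, and $\|\cdot\|_p$ refer to this random trajectory. The next two propositions are proved in Section~5.

\begin{prop}\label{prop:crude}
Almost surely, $Z_t$ exists on $[0,T]$ without collisions. For every $p<\infty$, we have $\|\sup_{t\le T}\max_i|z_i(t)|\|_p\le C_pN^3$.
\end{prop}

Since the flow preserves volume,
\[
\ell_t:=\log\frac{F_N(t)}{f_t^{\otimes N}}(Z_t)=\sum_{i}\bigl\{\log f_0(z_i(0))-\log f_t(z_i(t))\bigr\},
\]
and for every measurable $G\ge0$,
\begin{equation}\label{eq:change}
\E\bigl[e^{-\ell_t}G(Z_t)\bigr]\le\bE_t[G].
\end{equation}
For an admissible function $\ph$, set
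\[
D\ph=\partial_t\ph+v\cdot\nabla_x\ph+E\cdot\nabla_v\ph,\qquad
\cK\ph(t,z')=\int K(x-x')\cdot\nabla_v\ph(t,z)f_t(z)\,dz.
\]
Both are admissible, and $D+\cK$ is the dual of the linearized Vlasov operator.

\begin{prop}\label{prop:dual}
For $\ph\in\cS$ and $t\in[0,T]$, there is a unique bounded admissible function $s\mapsto U_{s,t}\ph$ that is annihilated by $D+\cK$ and equals $\ph$ at $s=t$.
\end{prop}

Define $\mu_N(t)=N^{-1}\sum_i\delta_{z_i(t)}$ and $\zeta_N(t)=\sqrt N(\mu_N(t)-f_t)$. For admissible $\ph$, the deviation from the linearized equation is measured by
\begin{equation}\label{eq:R}
\cR_t[\ph]=\sqrt N\Bigl\{\la\zeta_N(t),\ph_t\ra-\la\zeta_N(0),\ph_0\ra-\int_0^t\la\zeta_N(s),(D+\cK)\ph_s\ra\,ds\Bigr\}.
\end{equation}
Since $D\log f=\cK\log f=0$ and $\int f_t\log f_t$ is constant, we have $\ell_t=\cR_t[-\log f]$.

\begin{theorem}[entropy estimate]\label{th:entropy}
There are $C,c>0$ and, for each $\gamma>0$, a constant $C_\gamma$ such that
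\begin{equation}\label{eq:tail}
\PP(|\ell_t|>\lambda)\le Ce^{-c\lambda}+C_\gamma N^{-\gamma}
\end{equation}
for all $N\ge2$, $t\in[0,T]$, and $\lambda\ge0$. Moreover, \eqref{eq:entropy} holds, and
\[
\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\le C\sqrt{k/N},\qquad 1\le k\le N.
\]
\end{theorem}

\begin{theorem}[fluctuations]\label{th:fluct}
Let $1\le p<\infty$. The following hold with constants independent of $N$.
\begin{enumerate}
\item For admissible $\ph$, we have $\sup_{t}\|\cR_t[\ph]\|_p\le C$ and $\|\sup_t|\cR_t[\ph]|\|_p\le C\log N$.
\item For $\ph\in\cS$ and $t\in[0,T]$,
\[
\bigl\|\la\zeta_N(t),\ph\ra-\la\zeta_N(0),U_{0,t}\ph\ra\bigr\|_p\le CN^{-1/2}.
\]
\item The process $\zeta_N$ converges in law in $C([0,T];\cS')$ to the centered Gaussian process $\zeta$ with
$\E[\la\zeta(s),\ph\ra\la\zeta(t),\ph'\ra]=\Cov_{f_0}(U_{0,s}\ph,U_{0,t}\ph')$.
\end{enumerate}
\end{theorem}

Fix a smooth radial function $\chi\colon\R^2\to[0,1]$ that equals $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$. For $b\in\{1,2^{-1},2^{-2},\dots\}$, let $K_{>b}(x)=(1-\chi(x/b))K(x)$. The letters $b$, $\eta$, and $\eps$ always denote such dyadic numbers.

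\begin{theorem}[marginals]\label{th:marg}
Let $t\in[0,T]$.
\begin{enumerate}
\item For $\ph_1,\dots,\ph_k\in\cS$, we have $\la F_{N,k}(t)-f_t^{\otimes k},\ph_1\otimes\dots\otimes\ph_k\ra=O(1/N)$.
\item For each $s\in[0,T]$, there is a unique bounded linear functional $g_s$ on $L^2(f_s^{\otimes2})$ with
\[
g_s(\ph\otimes\ph')=\Cov_{f_0}(U_{0,s}\ph,U_{0,s}\ph')-\Cov_{f_s}(\ph,\ph'),\qquad\ph,\ph'\in\cS.
\]
For $\ph\in\cS$, both of the following limits exist, and
\[
\lim_{N\to\infty}N\la F_{N,1}(t)-f_t,\ph\ra
=\lim_{\eta\to0}\int_0^tg_s\bigl(K_{>\eta}(x-x')\cdot\nabla_vU_{s,t}\ph(z)\bigr)\,ds.
\]
\end{enumerate}
\end{theorem}

\begin{rem}
\begin{enumerate}
\item The functional $g_s$ is the limiting pair correlation, and the last formula is the Bogolyubov correction to the Vlasov equation; see \cite{Du} for smooth forces.
\item Suppose instead that the initial law has a density with respect to $\bP_0$ that is bounded in $L^q(\bP_0)$ for some $q>1$. By H\"older's inequality, \eqref{eq:entropy}, Theorem~\ref{th:fluct}(i)(ii), and the tightness of $\zeta_N$ remain valid. The case $q=2$ is the initial condition of \cite{DJ}.
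\item The qualitative results of \cite{DJ} allow more general forces and less regular $f$. We make no claim about the Coulomb force in three dimensions. In particular, Lemma~\ref{lem:impulse} uses the fact that the potential is logarithmic.
\end{enumerate}
\end{rem}

\section{Proof of Theorem~\ref{th:entropy}}
Put $L=(\log N)^2$. We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$, and $\alpha\lessapprox\beta$ if $\alpha\le CL^C\beta$, with $C$ independent of $N$, $t$, and particle labels. We assume that $N$ is large in terms of all fixed parameters. The remaining values of $N$ are covered by Proposition~\ref{prop:crude} and a change of constants.

\subsection{Estimates under the product measure}
Let $h=h(t,z_1,\dots,z_n)$ with $n\le3$. Denote by $P_jh$ the integral of $h$ against $f_t(z_j)\,dz_j$. We call $h$ \emph{degenerate} if $P_jh=0$ for all $j$. For $0\le j\le n$, define
\[
\|h\|_{(j)}=\sup_t\,\max_{|J|=j}\,\sup_{(z_i)_{i\in J}}\ \prod_{i\in J}\la z_i\ra^{-m}\Bigl(\int|h|^2\prod_{i\notin J}f_t(z_i)\,dz_i\Bigr)^{1/2},
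\]
where $J\subset\{1,\dots,n\}$. The exponent $m$ is independent of $N$ and is taken large enough for the finitely many families of kernels under discussion. We have $\|h\|_{(j-1)}\lesssim\|h\|_{(j)}$ and $\|P_ih\|_{(j)}\lesssim\|h\|_{(j)}$. A sum over distinct indices is denoted by $\sum^*$.

The next lemma is a version of the moment inequalities in \cite{GLZ}.

\begin{lemma}\label{lem:U}
If $h$ is degenerate and $p\ge2$, then, with an absolute constant $C_0$,
\[
\Bigl\|\sum\nolimits^*h(t,z_{i_1},\dots,z_{i_n})\Bigr\|_{L^p(\bP_t)}
\le C_0(pN)^{n/2}\|h\|_{(0)}+Cp^CN^{n/p}\sum_{j=1}^nN^{(n-j)/2}\|h\|_{(j)}.
\]
\end{lemma}
\begin{proof}
By the decoupling inequality \cite[Theorem~3.1.1]{PG}, we may take the $n$ arguments from $n$ independent samples, at the cost of a factor depending only on $n$. For independent centered random variables $\xi_i$ in a Hilbert space, \cite[Theorem~4.1]{Pi} gives
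\[
\Bigl\|\sum\xi_i\Bigr\|_{L^p}\le C\sqrt p\Bigl(\sum\|\xi_i\|_{L^2}^2\Bigr)^{1/2}+Cp\Bigl(\sum\|\xi_i\|_{L^p}^p\Bigr)^{1/p}
\]
with an absolute constant. Apply this to one sample, conditionally on the others. The first term is the Hilbert norm of a degenerate sum of order $n-1$. In the second term, such a sum appears after conditioning on the chosen sample. By induction, we obtain the bound
\[
C\sum_J(pN)^{(n-|J|)/2}(pN^{1/p})^{|J|}\,\bigl\|\|h\|_{L^2(z_i:\,i\notin J)}\bigr\|_{L^p(z_i:\,i\in J)}.
\]
It remains to note that $\|\la z\ra^m\|_{L^p(f_t)}\lesssim p^m$.
\end{proof}

\begin{defn}
Let $G=G_N(t,Z)$ be a sequence of functions.
\begin{enumerate}
\item $G$ is \emph{tame} if it is smooth and its derivatives of each order $j\ge0$ are bounded by $C_j(N\la Z\ra)^{C_j}$.
\item We write $G\prec\alpha_N$ if $\|G(t,\cdot)\|_{L^p(\bP_t)}\lessapprox\alpha_N$ for $p=L$.
\item $G$ has \emph{size} $\beta>0$ if $\|G(t,\cdot)\|_{L^p(\bP_t)}\le\beta p/e$ for all large $N$, all $t$, and $10\le p\le L$.
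\end{enumerate}
\end{defn}

Sizes are subadditive. If $G$ has size $\beta$, Markov's inequality gives
\begin{equation}\label{eq:size}
\bP_t(|G|>\beta\lambda)\le e^{-\lambda},\qquad10\le\lambda\le L.
\end{equation}
For functions $\ph(t,z)$ and $h(t,z,z')$, set
\[
S[\ph]=\sum_i\ph(t,z_i)-N\la f_t,\ph_t\ra,\qquad
Q[h]=\frac1{N-1}\sum_{i\ne j}\bigl((1-P_1)(1-P_2)h\bigr)(t,z_i,z_j).
\]
Lemma~\ref{lem:U} has the following consequences.
\begin{enumerate}
\item[(U.1)] If $h$ is degenerate, then $\sum^*h\prec\max_jN^{(n-j)/2}\|h\|_{(j)}$.
\item[(U.2)] If $n=2$ and $P_2h=0$, then $\sum_{j\ne i}h(t,z_i,z_j)\prec\sqrt N\|h\|_{(1)}+\|h\|_{(2)}$ for each $i$.
\item[(U.3)] If $n=2$, $\|h\|_{(0)}\le\beta$, $\|h\|_{(1)}\lesssim1$, and $\|h\|_{(2)}\lesssim N^{3/5}$, then $Q[h]$ has size $C\beta$ with an absolute constant $C$.
\end{enumerate}
For (U.2), condition on $z_i$ and use the case $n=1$. For (U.3), observe that the terms with $j\ge1$ contribute $\lessapprox N^{1/5-2/5}$ when $10\le p\le L$.

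\subsection{A corrector for the truncated force}
Let $\eps$ be the dyadic number in $(N^{-6/5}/2,N^{-6/5}]$, and define
\[
\mathsf F_i=\frac1{N-1}\sum_{j\ne i}K_{>\eps}(x_i-x_j),\qquad
\cA=\partial_t+\sum_i\bigl(v_i\cdot\nabla_{x_i}+\mathsf F_i\cdot\nabla_{v_i}\bigr).
\]
In this subsection and the next, we fix an admissible $\ph$ and a dyadic $\eta$ independent of $N$. Put $a=\nabla_v\ph$. We abbreviate the kernel $K_{>b}(x-x')\cdot a(t,z)$ to $K_{>b}\cdot a$.

\begin{prop}\label{prop:corr}
There are tame functions $G$ and $R'$ of size $C\eta^{1/4}$, with $C$ independent of $\eta$, such that $G$ and $R:=Q[K_{>\eta}\cdot a]+R'$ satisfy
\begin{gather}
\cA(S[\ph]-G)-S[(D+\cK)\ph]-R\prec N^{-1/5},\label{eq:c1}\\
\nabla_{v_i}G\prec N^{-2/5},\qquad
\mathsf F_i,\ \nabla_{x_i}G,\ \nabla_{v_i}R,\ \cA G\prec N^{1/5}.\label{eq:c2}
\end{gather}
\end{prop}
\begin{proof}
\emph{Step 1: construction.} Write $y=x-x'$ and $u=v-v'$. For $\eps<b\le\eta$, the function $K_b=K_{>b/2}-K_{>b}$ is odd, is supported in $\{|y|\le b\}$, and satisfies $|\nabla^jK_b|\lesssim b^{-1-j}$. Define
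\[
k_b(y,u)=\int_0^\infty e^{-s/\sqrt b}K_b(y-su)\,ds,\qquad
\bar a=\frac{a(t,z)-a(t,z')}2,\qquad H_b=k_b\cdot\bar a.
\]
Integration by parts gives $u\cdot\nabla_yk_b=K_b-b^{-1/2}k_b$. Let $D$ act on functions of $(t,z,z')$ by transport in both variables. Then $DH_b=K_b\cdot\bar a-r_b$, where
\[
r_b=b^{-1/2}k_b\cdot\bar a-\bigl[(E(x)-E(x'))\cdot\nabla_uk_b\bigr]\cdot\bar a-k_b\cdot D\bar a.
\]
Both $H_b$ and $r_b$ are symmetric in $(z,z')$. Set
\[
H=\sum_{\eps<b\le\eta}H_b,\qquad r=\sum_{\eps<b\le\eta}r_b,\qquad G=Q[H].
\]

To estimate these kernels, introduce
\[
m_b(y,u)=\frac{\sqrt b+|u|}{b}\int_0^\infty e^{-s/(2\sqrt b)}\bone_{\{|y-su|\le b\}}\,ds.
\]
The integral is at most $\min\{2\sqrt b,2b/|u|\}$. Hence
\begin{equation}\label{eq:mb}
m_b\le4,\qquad\int m_b\,dy\le2\pi b^{3/2}(1+|u|).
\end{equation}
Let $\omega$ stand for a fixed power of $\la z\ra\la z'\ra$. If $|y-su|\le b$, then $|\bar a|\lesssim\omega(1+s)(\sqrt b+|u|)$. Under the integral defining $k_b$, a derivative in $y$ costs a factor $1/b$, and a derivative in $u$ costs a factor $s/b$. Since $s^je^{-s/\sqrt b}\lesssim b^{j/2}e^{-s/(2\sqrt b)}$, we find
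\[
|\nabla_y^i\nabla_u^jk_b|\,|\bar a|\lesssim\omega b^{-i-j/2}m_b,\qquad
|\nabla_y^i\nabla_u^jk_b|\lesssim b^{-i-(j+1)/2}m_b.
\]
It follows that
\begin{equation}\label{eq:Hb}
|H_b|\lesssim\omega m_b,\quad
|\nabla_vH_b|+|r_b|\lesssim\omega b^{-1/2}m_b,\quad
|\nabla_xH_b|+|\nabla_vr_b|\lesssim\omega b^{-1}m_b.
\end{equation}
By \eqref{eq:mb}, $\|\omega m_b\|_{(1)}\lesssim b^{3/4}$. Summation over $b$ gives, with constants independent of $\eta$,
\begin{equation}\label{eq:norms}
\begin{aligned}
\|h\|_{(1)}&\lesssim\eta^{1/4},&\|h\|_{(2)}&\lesssim\eps^{-1/2}&&\text{for }h=H,\ \nabla_vH,\ r,\\
\|h\|_{(1)}&\lesssim\eps^{-1/4},&\|h\|_{(2)}&\lesssim\eps^{-1}&&\text{for }h=\nabla_xH,\ \nabla_vr.
\end{aligned}
\end{equation}
In particular, $G$ and $Q[r]$ have size $C\eta^{1/4}$ by (U.3).

Let $E_\eps=K_{>\eps}*\rho$, so that $|E_\eps-E|\lesssim\eps$, and put
\[
\Gamma=2(1-P_2)\nabla_vH,\qquad\tilde K(x,x')=K_{>\eps}(x-x')-E_\eps(x).
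\]
Both kernels are annihilated by $P_2$. We have $\|\tilde K\|_{(1)}\lessapprox1$ and $\|\tilde K\|_{(2)}\lesssim\eps^{-1}$, and
\[
\nabla_{v_i}G=\frac1{N-1}\sum_{j\ne i}\Gamma(z_i,z_j),\qquad
\delta_i:=\mathsf F_i-E_\eps(x_i)=\frac1{N-1}\sum_{j\ne i}\tilde K(x_i,x_j).
\]
There is a similar formula for $\nabla_{x_i}G$. The bounds for $\nabla_{v_i}G$, $\nabla_{x_i}G$, and $\mathsf F_i$ in \eqref{eq:c2} now follow from (U.2), and so does $\nabla_{v_i}Q[r]\prec N^{1/5}$.

\emph{Step 2: differentiation.} In the rest of this proof, $\simeq$ denotes equality up to a term $\prec N^{-1/5}$. Note that $N\eps\le N^{-1/5}$. Let $\cK_\eps$ be defined as $\cK$, with $K_{>\eps}$ in place of $K$. Splitting the kernel $a\cdot\tilde K$ by means of $P_1$ gives
\[
\sum_ia(t,z_i)\cdot\delta_i=Q[K_{>\eps}\cdot a]+S[\cK_\eps\ph].
\]
Since $|\cK_\eps\ph-\cK\ph|\lesssim\eps$, we obtain
\begin{equation}\label{eq:AS}
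\cA S[\ph]\simeq S[(D+\cK)\ph]+Q[K_{>\eps}\cdot a].
\end{equation}
By \eqref{eq:VP}, $D$ commutes with $P_1$ and $P_2$. Also, $Q[K_b\cdot\bar a]=Q[K_b\cdot a]$ because $K_b$ is odd. Therefore
\begin{equation}\label{eq:AG}
\cA G\simeq Q[(K_{>\eps}-K_{>\eta})\cdot a]-Q[r]+\sum_i\nabla_{v_i}G\cdot\delta_i.
\end{equation}

\emph{Step 3: the last term of \eqref{eq:AG}.} This term equals $(N-1)^{-2}\{\sum^*\Xi+\sum^*\Theta\}$, where
\[
\Xi(z,z',z'')=\Gamma(z,z')\cdot\tilde K(x,x''),\qquad\Theta(z,z')=\Xi(z,z',z').
\]
We have $P_2\Xi=P_3\Xi=0$, so $\Xi_1:=P_1\Xi$ and $\Xi-\Xi_1$ are degenerate kernels of orders two and three. From \eqref{eq:mb}, \eqref{eq:Hb}, and $|\tilde K|\lesssim1+(\eps+|y|)^{-1}$,
\[
\|\Xi\|_{(1)}\lessapprox1,\qquad\|\Xi\|_{(2)}\lessapprox\eps^{-1},\qquad\|\Xi\|_{(3)}\lesssim\eps^{-3/2}.
\]
Thus (U.1) gives $\sum^*(\Xi-\Xi_1)\prec N^{3/2}+N^{17/10}+N^{9/5}$.

Let $\vartheta=P_1P_2\Theta$. We have $\|\Theta\|_{(1)}\lessapprox\eps^{-1/2}$ and $\|\Theta\|_{(2)}\lesssim\eps^{-3/2}$. By the Cauchy--Schwarz inequality, $|P_1\Theta|+|P_2\Theta|\lessapprox\omega$. Decompose $\Theta-\vartheta$ into degenerate kernels of orders one and two. Then (U.1) gives
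\[
\sum\nolimits^*(\Theta-\vartheta)\prec N^{3/2}+N^{8/5}+N^{9/5}.
\]
Consequently,
\begin{equation}\label{eq:cubic}
\sum_i\nabla_{v_i}G\cdot\delta_i\simeq\frac{N-2}{N-1}Q[\Xi_1]+\frac N{N-1}\vartheta.
\end{equation}

To bound the two remaining terms, integrate by parts in $v$:
\[
\int\nabla_vH(z,z')\cdot\tilde K(x,x'')f_t(z)\,dz=-\int H(z,z')\,\tilde K(x,x'')\cdot\nabla_vf_t(z)\,dz.
\]
Use H\"older's inequality in $x$ with exponents $3$ and $3/2$. By \eqref{eq:mb} and \eqref{eq:Hb}, the right-hand side is bounded by $C\la z'\ra^m\sum_{b\le\eta}b^{1/2}$, uniformly in $x''$. Hence
\[
\|\Xi_1\|_{(2)}+|\vartheta|\lesssim\eta^{1/2}.
\]
Differentiating the same identity in $v'$ and using the Cauchy--Schwarz inequality, we also get $\|\nabla_{v'}\Xi_1\|_{(2)}\lessapprox1$. The kernel $\Xi_1$ does not depend on $v''$.

Finally, set
\[
R'=Q[r]-\frac{N-2}{N-1}Q[\Xi_1]-\frac N{N-1}\vartheta.
\]
It has size $C\eta^{1/4}$ by (U.3), and the preceding bounds give $\nabla_{v_i}R\prec N^{1/5}$. Relations \eqref{eq:AS}--\eqref{eq:cubic} give \eqref{eq:c1}. They also give $\cA G\prec N^{1/5}$, since $Q[K_{>\eps}\cdot a]\prec N^{1/5}$ by (U.1). All these functions are tame, because each differentiation costs at most a power of $\eps^{-1}$ and a polynomial weight.
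\end{proof}

\subsection{Close encounters}
Fix $M\ge1$ and $\gamma>0$, and define
\[
\theta=T\wedge\inf\{t\ge0\mid\ell_t\ge M\log N\}.
\]
By \eqref{eq:change}, for every $t$ and every measurable set $\mathcal B$,
\begin{equation}\label{eq:stop}
\PP(t\le\theta,\ Z_t\in\mathcal B)\le N^M\bP_t(\mathcal B).
\end{equation}
Let $\Delta=N^{-0.85}$ and $t_n=n\Delta$. For a configuration $Z$, we form a graph on $\{1,\dots,N\}$ by calling $i\ne j$ \emph{adjacent} if
\[
\min_{0\le s\le\Delta}|x_i-x_j+s(v_i-v_j)|\le2\eps.
\]

\begin{lemma}\label{lem:good}
There are constants $B$ and $k$, and events $\Omega_N$ with $\PP(\Omega_N^c)\lesssim N^{-\gamma}$, on which the following hold.
\begin{enumerate}
\item For $t\le\theta$, we have $\max_i|z_i(t)|\le L$ and $\min_{i\ne j}|x_i(t)-x_j(t)|\ge N^{-B}$.
\item For $t_n\le\theta$, the graph of $Z_{t_n}$ has at most $k$ non-isolated vertices.
\item Let $t\le\theta$, and let $w\in(\R^2)^N$ have at most $k$ nonzero entries, each of length at most $N^{-1/4}$. Then the bounds \eqref{eq:c1} and \eqref{eq:c2} hold in absolute value at the point $(t,X_t,V_t-w)$, with $\lessapprox$ in place of $\prec$.
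\end{enumerate}
\end{lemma}
\begin{proof}
(i): Take $B=M+\gamma+4$ and a time grid of mesh $N^{-B-1}$. Until (i) first fails, speeds are at most $L$ and accelerations at most $|\kappa|N^B$. If (i) fails, there is therefore a grid time $t\le\theta$ at which some $|z_i|\ge L-1$ or some $|x_i-x_j|\le2N^{-B}$. By \eqref{eq:stop}, this has probability at most
\[
CN^{B+1+M}\bigl(Ne^{-cL}+N^{2-2B}\bigr)\lesssim N^{-\gamma}.
\]

\noindent(ii): Given $z_i$ with $|z_i|\le L$, the set of adjacent $z_j$ with $|z_j|\le L$ has $f_t$-measure $\lesssim\eps(\eps+L\Delta)\lesssim LN^{-2.05}$. A graph with more than $2\nu$ non-isolated vertices contains a forest with $\nu$ edges, and there are at most $N^{2\nu}$ such forests. Integrating over the leaves of a forest one at a time, we see that (i) holds and (ii) fails with probability $\lesssim N^{1+M}(CLN^{-0.05})^\nu$. Choose $\nu$ large and put $k=2\nu$.

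\noindent(iii): Let $\Psi\prec\alpha_N$ be one of the bounds. By Markov's inequality, $\bP_t(|\Psi|>CL^C\alpha_N)\le e^{-L}$. If $\max_i|z_i|\le L$ and $w$ is as in the statement, then $f_t^{\otimes N}(X,V)\le2f_t^{\otimes N}(X,V-w)$, because $\log f$ is admissible. Thus, for fixed $(t,w)$, the probability that (i) holds, $t\le\theta$, and
\[
|\Psi(t,X_t,V_t-w)|>CL^C\alpha_N
\]
is at most $2N^Me^{-L}$. When (i) holds, tameness shows that $\Psi(t,X_t,V_t-w)$ is $N^C$-Lipschitz in $(t,w)$ for $t\le\theta$. It is therefore enough to consider a net of pairs $(t,w)$ whose cardinality is polynomial in $N$, approximating $t$ from below. A union bound over this net and the particle labels completes the proof.
\end{proof}

Fix $t=t_n\le\theta$. For $t\le s\le t_{n+1}\wedge\theta$, define the impulse due to close encounters by
\[
w_i(s)=\frac1{N-1}\sum_{j\ne i}\int_t^sK_{\le\eps}\bigl(x_i(s')-x_j(s')\bigr)\,ds',\qquad K_{\le\eps}=K-K_{>\eps}.
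\]
In the attractive case, $w_i$ may have very large total variation. The next lemma bounds its values.

\begin{lemma}\label{lem:impulse}
On $\Omega_N$, at most $k$ of the functions $w_i$ are nonzero, and
\[
|w_i(s)|+|z_i(s)-z_i(t)|\lesssim N^{-0.49},\qquad
\Bigl|\sum_ia(t,z_i(t))\cdot w_i(s)\Bigr|\lessapprox N^{-0.98}.
\]
\end{lemma}
\begin{proof}
Let $I$ be the set of non-isolated vertices of the graph of $Z_t$, and let $u_{ij}=|v_i(t)-v_j(t)|$. Put $\tau=0.01/(k^2+1)$. Among the $k^2$ intervals
\[
\bigl(N^{-1/2+j\tau},N^{-1/2+(j+1)\tau}\bigr],\qquad1\le j\le k^2,
\]
there is one, say $(u_-,u_+]$, that contains none of the relative speeds within $I$. Since $u_+\ge2u_-$, the condition $u_{ij}\le u_-$ is an equivalence relation on $I$.

Consider the maximal interval starting at $t$ on which
\begin{equation}\label{eq:boot}
|v_i(s)-v_i(t)|\le u_+/4\quad\text{for all }i.
\end{equation}
On this interval, each particle stays within $\Delta u_+\le N^{-1.34}\le\eps/2$ of its free trajectory. Thus only adjacent pairs interact through $K_{\le\eps}$, and $w_i=0$ for $i\notin I$. By Lemma~\ref{lem:good}(iii),
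\begin{equation}\label{eq:far}
\int|\mathsf F_i|\,ds\lessapprox\Delta N^{1/5}=N^{-0.65}.
\end{equation}
Let $i,j\in I$ be inequivalent. By \eqref{eq:boot}, the component of $x_i-x_j$ in the direction of $v_i(t)-v_j(t)$ increases at speed at least $u_{ij}/2$. Lemma~\ref{lem:good}(i) then gives
\begin{equation}\label{eq:fast}
\frac1{N-1}\int|K_{\le\eps}(x_i-x_j)|\,ds
\lesssim\frac1{Nu_{ij}}\int_{-1}^1\frac{d\xi}{\max\{|\xi|,N^{-B}\}}
\lesssim\frac{\log N}{Nu_{ij}}.
\end{equation}
The integrals in \eqref{eq:far} and \eqref{eq:fast} are both at most $u_-$ for large $N$.

We have $K_{\le\eps}=-\nabla\phi$ for a radial function $\phi$ with $|\phi(y)|\lesssim\log N$ on $\{|y|\ge N^{-B}\}$. Let $J$ be an equivalence class, and let $v_*$ be the velocity of one of its members at time $t$. Consider the energy
\[
\frac12\sum_{i\in J}|v_i(s)-v_*|^2+\frac1{N-1}\sum_{i,j\in J,\ i<j}\phi(x_i(s)-x_j(s)).
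\]
The forces $K_{\le\eps}$ within $J$ cancel in its derivative. The other forces have total integral $\lesssim u_-$ by \eqref{eq:far} and \eqref{eq:fast}. Hence $\bar v=\sup_s\max_{i\in J}|v_i(s)-v_*|$ satisfies
\[
\bar v^2\lesssim u_-^2+N^{-1}\log N+u_-\bar v,
\]
and so $\bar v\lesssim u_-$. It follows that $|v_i(s)-v_i(t)|\lesssim u_-=N^{-\tau}u_+$ for every $i$. This improves \eqref{eq:boot}, which therefore holds up to $t_{n+1}\wedge\theta$. We conclude that $|w_i(s)|+|z_i(s)-z_i(t)|\lesssim u_-\le N^{-0.49}$.

For the last assertion, note that adjacent particles satisfy $|x_i(t)-x_j(t)|\le2\eps+2L\Delta\le u_-$, and that $a$ has Lipschitz constant $\lessapprox1$ on $\{|z|\le L\}$. The two members of an inequivalent adjacent pair give each other opposite impulses. By \eqref{eq:fast}, their contribution to the sum is $\lessapprox u_{ij}/(Nu_{ij})=N^{-1}$. The part of $w_i$ due to particles equivalent to $i$ has length $\lesssim u_-$. These parts sum to zero over each connected component of the graph induced on a class. Such a component has diameter $\lesssim u_-$ in phase space, so it contributes $\lessapprox u_-^2\le N^{-0.98}$.
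\end{proof}

From now on, $G_t$ and $R_t$ denote $G(t,Z_t)$ and $R(t,Z_t)$.

\begin{prop}\label{prop:path}
On $\Omega_N$,
\begin{equation}\label{eq:path}
\Bigl|\cR_t[\ph]-G_t+G_0-\int_0^tR_s\,ds\Bigr|\le N^{-1/30},\qquad t\le\theta,
\end{equation}
and $|G_s-G_{t_n}|\le1$ whenever $t_n\le s\le t_{n+1}\wedge\theta$.
\end{prop}
\begin{proof}
Let $\Phi=S[\ph]-G$ and $\Psi=S[(D+\cK)\ph]+R$. The expression to be estimated in \eqref{eq:path} is $\Phi(t,Z_t)-\Phi(0,Z_0)-\int_0^t\Psi(s,Z_s)\,ds$.

On $[t_n,t_{n+1}\wedge\theta]$, put $\tilde Z_s=(X_s,V_s-w(s))$. Then $\tilde Z_{t_n}=Z_{t_n}$. Since $\mathsf F_i$ depends only on the positions,
\[
\frac d{ds}\Phi(s,\tilde Z_s)=(\cA\Phi)(s,\tilde Z_s)+\sum_iw_i(s)\cdot\nabla_{x_i}\Phi(s,\tilde Z_s).
\]
Lemma~\ref{lem:good}(iii) applies on the whole segment joining $\tilde Z_s$ to $Z_s$. On this segment, $\nabla_{x_i}\Phi$ and $\nabla_{v_i}\Psi$ have length $\lessapprox N^{1/5}$. By \eqref{eq:c1} and Lemma~\ref{lem:impulse},
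\begin{equation}\label{eq:p1}
\Bigl|\frac d{ds}\Phi(s,\tilde Z_s)-\Psi(s,Z_s)\Bigr|\lessapprox N^{-1/5}+N^{1/5-0.49}.
\end{equation}
Taylor's formula and Lemma~\ref{lem:impulse} also give
\begin{align*}
|S[\ph](s,Z_s)-S[\ph](s,\tilde Z_s)|&\lessapprox\Bigl|\sum_ia(t_n,z_i(t_n))\cdot w_i(s)\Bigr|+N^{-0.98}\lessapprox N^{-0.98},\\
|G(s,Z_s)-G(s,\tilde Z_s)|&\lessapprox N^{-2/5-0.49}=N^{-0.89}.
\end{align*}
Integrate \eqref{eq:p1} and add these errors over the $O(N^{0.85})$ intervals. The total is $\lessapprox N^{-0.04}$, which proves \eqref{eq:path}. The same computation with $G$ in place of $\Phi$ gives $|G_s-G_{t_n}|\lessapprox\Delta N^{1/5}+N^{-0.89}$.
\end{proof}

\subsection{A differential inequality with a decreasing exponent}
Now take $\ph=-\log f$, so that $\cR_t[\ph]=\ell_t$. Fix $\eta$ so small that $G$ has size $1/8$. By (U.3), $R$ has some finite size $\beta$. Set
\[
\Lambda=16\beta,\qquad q(t)=e^{-\Lambda t}.
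\]
These choices do not depend on $M$ or $\gamma$. Define
\[
Y_t=\min\Bigl\{M\log N,\ |G_0|+\int_0^t|R_s|\,ds\Bigr\},\qquad
\sigma(t)=\E\bigl[\bone_{\Omega_N}\exp\bigl(q(t\wedge\theta)Y_{t\wedge\theta}\bigr)\bigr].
\]
By \eqref{eq:path} and the definition of $\theta$,
\begin{equation}\label{eq:lY}
\ell_t\le Y_t+|G_t|+1\quad\text{on }\Omega_N\cap\{t\le\theta\}.
\end{equation}

\begin{lemma}\label{lem:sigma}
There is $C_1$, independent of $M$ and $\gamma$, such that $\E[\bone_{\Omega_N}e^{q(T)Y_\theta}]\le C_1$ for all large $N$.
\end{lemma}
\begin{proof}
The process $Y$ is absolutely continuous, and
\[
(qY)'\le q\,(|R|-\Lambda Y).
\]
The right-hand side is negative unless $Y_t\le|R_t|/\Lambda$. In that case, on $\Omega_N\cap\{t\le\theta\}$, inequality \eqref{eq:lY} gives
\[
e^{q(t)Y_t+\ell_t}\le\min\bigl\{N^{2M},\ e^{2|R_t|/\Lambda+|G_t|+1}\bigr\}.
\]
This bound is a function of $(t,Z_t)$ alone. We can therefore apply \eqref{eq:change}, and we obtain, for almost every $t$,
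\begin{equation}\label{eq:diff}
\sigma'(t)\le\bE_t\Bigl[|R|\min\bigl\{N^{2M},\ e^{2|R|/\Lambda+|G|+1}\bigr\}\Bigr].
\end{equation}
Differentiation under the expectation is justified by the tameness of $R$ and Proposition~\ref{prop:crude}.

Let $\xi=\max\{8|G|,|R|/\beta\}$. By \eqref{eq:size}, $\bP_t(\xi>\lambda)\le2e^{-\lambda}$ for $10\le\lambda\le L$. The integrand in \eqref{eq:diff} is at most $\beta\xi e^{\xi/4+1}$, so the set $\{\xi\le L\}$ contributes at most $C\beta$ with an absolute constant $C$. By the Cauchy--Schwarz inequality, its complement contributes at most $C\beta N^{2M}e^{-L/2}$, which tends to zero. In the same way,
\[
\sigma(0)\le\bE_0\bigl[\min\{N^M,e^{|G|}\}\bigr]\le C
\]
for large $N$. Thus $\sigma(T)\le C(1+\beta T)$. Since $q(\theta)\ge q(T)$ and $Y\ge0$, the claim follows.
\end{proof}

\subsection{Removal of the stopping time}
On $\Omega_N\cap\{\theta<T\}$, we have $\ell_\theta=M\log N$. By \eqref{eq:lY} and Proposition~\ref{prop:path}, either $Y_\theta\ge\frac M2\log N-2$, or $|G_{t_n}|>\frac M2\log N$ for some $t_n\le\theta$. Lemma~\ref{lem:sigma}, \eqref{eq:size}, and \eqref{eq:stop} give
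\[
\PP(\theta<T)\lesssim N^{-\gamma}+N^{-q(T)M/2}+N^{1+M-4M}.
\]
As $q(T)$ is independent of $M$, we may choose $M=M(\gamma)$ so that
\begin{equation}\label{eq:theta}
\PP(\theta<T)\lesssim N^{-\gamma}.
\end{equation}

Fix $t$ and $\lambda\ge10$. On $\Omega_N\cap\{\theta=T,\ \ell_t>\lambda\}$, either $Y_T\ge\lambda/2-1$ or $|G_t|\ge\ell_t/2$. By Lemma~\ref{lem:sigma}, the first alternative has probability at most $Ce^{-q(T)\lambda/2}$. By \eqref{eq:change} and \eqref{eq:size}, the second has probability at most
\[
\bE_t\bigl[\min\{N^M,e^{2|G|}\}\bone_{\{|G|>\lambda/2\}}\bigr]\le Ce^{-3\lambda}+N^Me^{-L}.
\]
In addition, $\PP(\ell_t<-\lambda)\le e^{-\lambda}$ by \eqref{eq:change}. This proves \eqref{eq:tail}.

We record how to pass from tails to moments. For any random variable $\xi$,
\begin{equation}\label{eq:mom}
\E|\xi|^p\le\int_0^Np\lambda^{p-1}\PP(|\xi|>\lambda)\,d\lambda+\|\xi\|_{2p}^p\,\PP(|\xi|>N)^{1/2}.
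\end{equation}
Suppose that $\xi=\xi_N$ satisfies a bound of the form \eqref{eq:tail} for every $\gamma$, and that $\|\xi\|_{2p}$ grows at most polynomially in $N$. Then $\varlimsup_N\|\xi\|_p$ is bounded in terms of $p$, $c$, and $C$ alone.

By Proposition~\ref{prop:crude}, this applies to $\ell_t$, uniformly in $t$. Since $\Ent(F_N(t)\mid f_t^{\otimes N})=\E\ell_t$, we obtain \eqref{eq:entropy}. Superadditivity of the entropy relative to a product measure gives
\[
\lfloor N/k\rfloor\Ent(F_{N,k}(t)\mid f_t^{\otimes k})\le\Ent(F_N(t)\mid f_t^{\otimes N})
\]
for $1\le k\le N$. Pinsker's inequality completes the proof of Theorem~\ref{th:entropy}.

\section{Proof of Theorems~\ref{th:fluct} and \ref{th:marg}}
\subsection{Estimates under the true law}
\begin{lemma}\label{lem:transfer}
Let $\Psi$ be tame and have size $\beta$. Then $\Psi(t,Z_t)/\beta$ satisfies a bound of the form \eqref{eq:tail}, uniformly in $t$, with $C$ and $c$ independent of $\Psi$. Moreover,
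\[
\varlimsup_{N\to\infty}\sup_t\|\Psi(t,Z_t)\|_p\le C_p\beta,
\]
where $C_p$ is independent of $\Psi$.
\end{lemma}
\begin{proof}
For $10\le\lambda\le L$, inequalities \eqref{eq:change} and \eqref{eq:size} give
\[
\PP(|\Psi(t,Z_t)|>\beta\lambda)\le\PP(\ell_t>\lambda/2)+e^{\lambda/2}e^{-\lambda}.
\]
Apply \eqref{eq:tail}. For $\lambda>L$, use the bound at $\lambda=L$, which is $O(N^{-\gamma})$ for every $\gamma$. The moment bound follows from \eqref{eq:mom} and Proposition~\ref{prop:crude}.
\end{proof}

Let $\ph$ be any admissible function, and let $G$, $R$, and $R'$ be given by Proposition~\ref{prop:corr}. The stopping time $\theta$ does not depend on $\ph$. By \eqref{eq:theta}, inequality \eqref{eq:path} holds for all $t\le T$ outside an event whose probability is $O(N^{-\gamma})$ for every $\gamma$. By Proposition~\ref{prop:crude}, the supremum over $t$ of its left-hand side has moments of at most polynomial growth in $N$. Hence, for each $p<\infty$,
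\begin{equation}\label{eq:Lp}
\lim_{N\to\infty}\Bigl\|\sup_{t\le T}\Bigl|\cR_t[\ph]-G_t+G_0-\int_0^tR_s\,ds\Bigr|\Bigr\|_p=0.
\end{equation}
Applying Lemma~\ref{lem:transfer} to $G$ and $R'$, we deduce that
\begin{equation}\label{eq:eta}
\varlimsup_{N\to\infty}\sup_{t\le T}\Bigl\|\cR_t[\ph]-\int_0^tQ[K_{>\eta}\cdot\nabla_v\ph](s,Z_s)\,ds\Bigr\|_p\le C\eta^{1/4},
\end{equation}
with $C$ independent of $\eta$.

\subsection{The fluctuation process}
\begin{proof}[Proof of Theorem~\ref{th:fluct}]
(i): The first bound follows from \eqref{eq:Lp} and Lemma~\ref{lem:transfer}. Given $\gamma$, that lemma and a union bound show that $\max_n|G_{t_n}|\le C\log N$ outside an event of probability $O(N^{-\gamma})$. By the last assertion of Proposition~\ref{prop:path} and \eqref{eq:theta}, the same is true of $\sup_t|G_t|$. Take $\gamma$ large and use Proposition~\ref{prop:crude} on the exceptional event. Then \eqref{eq:Lp} gives the second bound.

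\noindent(ii): By \eqref{eq:R}, the difference in question is $N^{-1/2}\cR_t[U_{\cdot,t}\ph]$.

\noindent(iii): The finite-dimensional distributions converge by (ii) and the central limit theorem at time zero. By Mitoma's theorem~\cite{Mi}, it remains to show that $\la\zeta_N(\cdot),\ph\ra$ is tight in $C([0,T])$ for each $\ph\in\cS$. We have
\[
\la\zeta_N(t),\ph\ra=\la\zeta_N(0),\ph\ra+\int_0^t\la\zeta_N(s),\psi_s\ra\,ds+N^{-1/2}\cR_t[\ph],
\]
where $\psi=(D+\cK)\ph$ is bounded. By (i), the last term tends to zero in probability, uniformly in $t$. Hoeffding's inequality gives $\bE_s[\exp(cN^{-1}S[\psi]^2)]\le2$ for some $c>0$. The entropy inequality then yields
\[
c\,\E\la\zeta_N(s),\psi_s\ra^2\le\Ent(F_N(s)\mid f_s^{\otimes N})+\log2\le C.
\]
The integral term is thus bounded in mean square in $H^1(0,T)$, which embeds compactly in $C([0,T])$.
\end{proof}

\subsection{The correction of order $1/N$}
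\begin{proof}[Proof of Theorem~\ref{th:marg}]
(i): Since $\E\zeta_N(0)=0$,
\begin{equation}\label{eq:first}
N\la F_{N,1}(t)-f_t,\ph\ra=\sqrt N\,\E\la\zeta_N(t),\ph\ra=\E\cR_t[U_{\cdot,t}\ph].
\end{equation}
This is bounded by Theorem~\ref{th:fluct}(i). By exchangeability,
\[
\la F_{N,k}(t),\ph_1\otimes\dots\otimes\ph_k\ra=\E\prod_{j=1}^k\bigl(\la f_t,\ph_j\ra+N^{-1/2}\la\zeta_N(t),\ph_j\ra\bigr)+O(1/N).
\]
The terms linear in $\zeta_N$ are $O(1/N)$ by \eqref{eq:first}. The terms of higher degree are $O(1/N)$ because Theorem~\ref{th:fluct}(ii) bounds all moments of $\la\zeta_N(t),\ph_j\ra$.

\noindent(ii): Fix $s$ and $\ph,\ph'\in\cS$. Let $\bar\ph=\ph-\la f_s,\ph\ra$, and define $\bar\ph'$ likewise. Then
\[
Q[\ph\otimes\ph'](s,Z_s)=\frac N{N-1}\bigl\{\la\zeta_N(s),\ph\ra\la\zeta_N(s),\ph'\ra-\la\mu_N(s),\bar\ph\bar\ph'\ra\bigr\}.
\]
By Theorems~\ref{th:entropy} and \ref{th:fluct}(ii), its expectation converges to the stated value of $g_s(\ph\otimes\ph')$.

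Let $h(z,z')$ be any fixed kernel of polynomial growth. Statement (U.3) and Lemma~\ref{lem:transfer}, used at the single time $s$, give
\[
\varlimsup_{N\to\infty}\E\bigl|Q[h](s,Z_s)\bigr|\le C\|h\|_{L^2(f_s^{\otimes2})},
\]
with $C$ independent of $h$. Finite sums of products $\ph\otimes\ph'$ are dense in $L^2(f_s^{\otimes2})$. It follows that $g_s$ has a unique bounded linear extension, and that $\E Q[h](s,Z_s)\to g_s(h)$ for every such $h$.

Denote by $\alpha_N$ the quantity \eqref{eq:first}, and by $\beta_\eta$ the integral in the statement of the theorem. Apply \eqref{eq:eta} to $U_{\cdot,t}\ph$. Lemma~\ref{lem:transfer} allows dominated convergence in $s$, and we obtain
\[
\varlimsup_{N\to\infty}|\alpha_N-\beta_\eta|\le C\eta^{1/4}.
\]
Hence $\alpha_N$ and $\beta_\eta$ converge to a common limit.
\end{proof}

\section{Auxiliary propositions and examples}
\begin{proof}[Proof of Proposition~\ref{prop:crude}]
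Let $\lambda\ge1$ and $\delta=e^{-\lambda}$. Suppose that $\max_i|z_i(0)|\le\lambda$, and stop the motion at time $T$ or when two particles first come within distance $\delta$. The energy
\[
\frac12\sum_i|v_i|^2-\frac\kappa{N-1}\sum_{i<j}\log|x_i-x_j|
\]
is conserved. The maximal speed $\bar v$ up to any time before stopping therefore satisfies
\[
\bar v^2\lesssim N\lambda^2+N\log(2\lambda+2T\bar v).
\]
Thus $\max_i|z_i|\le CN\lambda$, and the solution exists until it is stopped.

Take a time grid of mesh $\delta/(CN\lambda)$. If distance $\delta$ is reached by time $T$, then some pair is within distance $3\delta$ at a grid time not later than the stopping time. At each time, the flow is injective and preserves volume on its domain. The probability of this event is consequently at most
\[
\frac{CN\lambda}\delta\,\|f_0\|_\infty^N\,N^2\delta^2(CN\lambda)^{4N}.
\]
This is at most $e^{-\lambda/2}$ if $\lambda\ge C'N^2$ with $C'$ large. Also, $\PP(\max_i|z_i(0)|>\lambda)\le CNe^{-c\lambda}$. So, for $\lambda\ge C'N^2$, the solution exists on $[0,T]$ and satisfies $\max_i|z_i|\le CN\lambda$, except with probability $Ce^{-c'\lambda}$. Both assertions follow.
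\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
Let $\Phi_{s',s}$ be the flow of the vector field $(v,E)$ from time $s$ to time $s'$. Its derivatives in $z$ of every positive order are bounded. Integration by parts gives
\[
\cK\psi(s,z')=\int K(x'-x)\cdot\Bigl(\int\psi\,\nabla_vf_s\,dv\Bigr)dx.
\]
Since $K\in L^1+L^\infty$ and the derivatives of $f$ decay exponentially, $\cK$ is bounded on $C_b^n(\R^4)$ for every $n\ge0$, uniformly in time. The equation
\[
\psi_s=\ph\circ\Phi_{t,s}+\int_s^t(\cK\psi)_{s'}\circ\Phi_{s',s}\,ds'
\]
therefore has a unique bounded solution on $[0,T]$, given by Picard iteration, and all its derivatives in $z$ are bounded. The equation is equivalent to $(D+\cK)\psi=0$ with $\psi_t=\ph$. This identity shows inductively that the time derivatives of $\psi$ grow at most polynomially in $z$.
\end{proof}

\begin{example}\label{ex}
Let $f_0=e^{-W}$ be a probability density, where $W$ is smooth, all derivatives of $W$ grow at most polynomially, and $W(z)\ge c|z|-C$. Nondegenerate Gaussian densities and their finite mixtures are of this form. By the classical theory of \eqref{eq:VP} in two dimensions~\cite{UO,Ho}, there is a global classical solution for either sign of $\kappa$, with $E$ and $\nabla_xE$ bounded on finite time intervals.

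We have $\log f_t=-W\circ\Phi_{0,t}$, and $\la\Phi_{0,t}z\ra$ is comparable to $\la z\ra$. Thus $f$ and its first derivatives decay exponentially, and $E\in C_b^{1,1/2}$. If $E\in C_b^{n,1/2}$, then the flow, and hence $\rho$, have the same spatial regularity. Schauder estimates give $E\in C_b^{n+1,1/2}$. By induction and \eqref{eq:VP}, $\log f$ is admissible. Assumption~\ref{as}, and with it Theorems~\ref{th:entropy}--\ref{th:marg}, thus hold for every $T>0$.
\end{example}

\begin{thebibliography}{99}
\bibitem{BH} W.~Braun and K.~Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, Comm. Math. Phys. 56 (1977).
\bibitem{BDJ} D.~Bresch, M.~Duerinckx, and P.-E.~Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.
\bibitem{BJS} D.~Bresch, P.-E.~Jabin, and J.~Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations, arXiv:2203.15747.
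\bibitem{Cr} A.~B.~Cruzeiro, \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires, J. Funct. Anal. 54 (1983).
\bibitem{PG} V.~H.~de la Pe\~na and E.~Gin\'e, Decoupling: From Dependence to Independence, Springer, 1999.
\bibitem{Do} R.~L.~Dobrushin, Vlasov equations, Funct. Anal. Appl. 13 (1979).
\bibitem{Du} M.~Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, Comm. Math. Phys. 382 (2021).
\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin, A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.
\bibitem{FP} M.~Feistl-Held and P.~Pickl, On the mean-field limit for the Vlasov--Poisson system in two dimensions, preprint, 2025.
\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a, and J.~Zinn, Exponential and moment inequalities for $U$-statistics, in: High Dimensional Probability II, Birkh\"auser, 2000.
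\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, and R.~Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).
\bibitem{Gr} L.~Gross, Logarithmic Sobolev inequalities, Amer. J. Math. 97 (1975).
\bibitem{HJ} M.~Hauray and P.-E.~Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{HM} M.~Hino and K.~Matsuura, An integrated version of Varadhan's asymptotics for lower-order perturbations of strong local Dirichlet forms, arXiv preprint, November 2016.
\bibitem{Ho} E.~Horst, On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation I, II, Math. Methods Appl. Sci. 3 (1981) and 4 (1982).
\bibitem{JW} P.-E.~Jabin and Z.~Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, J. Funct. Anal. 271 (2016).
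\bibitem{LP} D.~Lazarovici and P.~Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Mi} I.~Mitoma, Tightness of probabilities on $C([0,1];\cS')$ and $D([0,1];\cS')$, Ann. Probab. 11 (1983).
\bibitem{NN} P.~T.~Nam and T.~T.~Nguyen, Propagation of chaos with singular potentials: A weighted duality approach, arXiv:2611.25687.
\bibitem{Pi} I.~Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, Ann. Probab. 22 (1994).
\bibitem{UO} S.~Ukai and T.~Okabe, On classical solutions in the large in time of two-dimensional Vlasov's equation, Osaka J. Math. 15 (1978).
\end{thebibliography}

\end{document}
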